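\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{crl}[dfn]{Corollary}
\newtheorem{prop}[dfn]{Proposition}
\newenvironment{MainTheorem}
{\trivlist\item[]\noindent{\bf Main Theorem.}\enspace\ignorespaces}
{\endtrivlist}

\def\O{\mathcal O}
\def\U{\mathcal U}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Chat{\widehat{\mathbb C}}
\def\dbar{\bar\partial}
\def\cf{{\em cf. }}

\title{Bases in spaces of holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the open Riemann surfaces $X$ whose Fr\'echet space $\O(X)$ of
holomorphic functions has a Schauder basis. The answer is that
\begin{center}
$\O(X)$ has a basis if and only if, outside some compact set,\\
every end of $X$ is either parabolic or regular.
\end{center}
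In particular, the basis problem for spaces of holomorphic functions has a
negative answer, already for the unit disk minus the points $1-1/n$.

\smallskip
We also:\\
-- decide the problem for every plane domain, in terms of its irregular boundary points;\\
-- show that only three spaces $\O(X)$ with a basis occur in dimension one;\\
-- give a contractible domain of holomorphy in $\C^2$ with no basis.
\end{abstract}
\maketitle \thispagestyle{empty}

\noindent
Let $X$ be a connected Stein manifold. A {\em basis} of $\O(X)$ is a sequence
$(e_\nu)$ such that each $f\in\O(X)$ has exactly one expansion
$f=\sum c_\nu e_\nu$ converging uniformly on compact sets. Taylor and Laurent
series are the first examples. The basis problem asks: ``Does $\O(X)$ always
have a basis?'' (For its background, see \cite{Mit-Hen} and the survey \cite{Zak2}.)

The answer is yes in two extreme situations. Denote by $\Delta$ the unit disk,
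and let $n=\dim X$. If $X$ is hyperconvex, then $\O(X)\simeq\O(\Delta^n)$, by
work of Zakharyuta and Aytuna (\cf \cite{Zak1}, \cite{Zak2}, \cite{Ayt}). If all
plurisubharmonic functions on $X$ that are bounded above are constant, then
$\O(X)\simeq\O(\C^n)$, by Aytuna, Krone and Terzio\u glu (\cf \cite{AKT}).

On the negative side, Mityagin and Zobin built nuclear Fr\'echet spaces with no
basis (\cf \cite{Mit-Zob}, \cite{Dja-Mit}), and Moscatelli found a different
construction (\cf \cite{Mos}). Doma\'nski and Vogt proved that the
non-metrizable space of real-analytic functions has no basis (\cf \cite{Dom-Vog}).

As far as we know, the problem for $\O(X)$ has remained open, even when $X$ is
a plane domain.

\smallskip
Here we solve it negatively in every dimension, and give a complete
criterion in dimension one. The method resembles that of Zaffran's study of
bundles over annuli \cite{Zaf}: one shows that a single function must obey
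several growth estimates at once, and a Phragm\'en-Lindel\"of argument proves
that this is too much to ask.

\section{Setting and results}\noindent
Isomorphisms between function spaces are isomorphisms of Fr\'echet spaces.

\medskip
Let $X$ be a connected, non-compact Riemann surface, of any genus. A {\em core}
is a compact set $K\subset X$ which is the closure of a smoothly bounded domain,
and such that no component of $X-K$ is relatively compact. These finitely many
components are the {\em ends} of $K$. Cores exhaust $X$, and they are
holomorphically convex by the Runge-Behnke-Stein theorem.

\smallskip
If $K$ lies in the interior of another core $K'$, let $p_{K,K'}$ be the
continuous function on $K'$ that equals $1$ on $K$, equals $0$ on $\partial K'$,
and is harmonic in between. It is positive in the interior of $K'$. When $K'$
grows to $X$, these functions increase, locally uniformly, to a continuous
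function
$$p_K: X\rightarrow (0,1],$$
harmonic on $X-K$. An end $V$ of $K$ is called
\begin{itemize}
\item {\em parabolic} if $p_K=1$ on $V$;
\item {\em regular} if $p_K(x)\rightarrow 0$ when $x\in V$ leaves every compact subset of $X$;
\item {\em mixed} if it is neither parabolic nor regular.
\end{itemize}

\medskip
\begin{MainTheorem}
$\O(X)$ has a basis if and only if some core of $X$ has no mixed end.
\end{MainTheorem}

\medskip\noindent
Both implications hold in a stronger form. Denote by $\U$ the class of spaces
isomorphic to a complemented subspace of a Fr\'echet space with an unconditional
basis. In a nuclear Fr\'echet space, such as $\O(X)$, every basis is absolute and
hence unconditional (the Dynin-Mityagin theorem, \cf \cite{Mei-Vog} \S 28). So if
$\O(X)$ has a basis, then $\O(X)\in\U$.

In Sect. \ref{only_if} we obtain a core with no mixed end from the sole
assumption that $\O(X)\in\U$. This is the main point of the paper. In
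Sect. \ref{if} we identify $\O(X)$ when such a core exists. That step is a
reduction to the two theorems quoted above, and is known for plane domains
(\cf \cite{Zak2}). Together they give the

\begin{crl}
\label{three}
Let $X$ be a connected, non-compact Riemann surface. Either $\O(X)$ is isomorphic
to one of
$$\O(\Delta),\qquad \O(\C),\qquad \O(\Delta)\times\O(\C),$$
or $\O(X)\not\in\U$.
\end{crl}

\subsection{Case of a plane domain.}
Regularity of boundary points is meant in the sense of the Dirichlet problem.
We refer to \cite{Ran} for the potential theory used in this paragraph.

\begin{thm}
\label{plane}
Let $D\subsetneq\Chat$ be a domain, and $I$ the set of its irregular boundary
points. Then $\O(D)$ has a basis if and only if $I$ is both open and closed in
$\Chat-D$.
\end{thm}
\begin{proof}
The ends of a core $K\subset D$ are the sets $V=D\cap W$, where $W$ is a
component of $\Chat-K$. On $V$, the function $p_K$ solves the generalized
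Dirichlet problem with values $1$ on $\partial W$ and $0$ on $W\cap\partial D$.
Thus $V$ is parabolic exactly when $W-D$ is polar, and then $W-D\subset I$.
By the barrier criterion, $V$ is regular exactly when $W\cap I=\emptyset$.

If $K$ has no mixed end, it follows that $I$ is a union of some of the sets $W-D$,
which are open and closed in $\Chat-D$.

Conversely, let $I$ be open and closed in $\Chat-D$. It is polar by Kellogg's
theorem. Take a neighborhood $\Omega$ of $I$ whose closure meets $\Chat-D$ only
along $I$, and a core $K\subset D$ containing $\partial\Omega$. Each $W-D$ is
either contained in $I$ or disjoint from $I$, so $K$ has no mixed end. The Main
Theorem now applies in both directions.
\end{proof}

\noindent
The condition can fail in two ways.
\begin{enumerate}
\item[(a)] $I$ is not closed. This happens for
$D=\Delta-\{1-1/n\ |\ n\geq 2\}$, so $\O(D)$ has no basis.
\item[(b)] $I$ is not open. Take $0<r_n\leq 2^{-n-2}$, and remove from $\Delta$
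the origin and the disks $|z-2^{-n}|\leq r_n$, $n\geq 1$. Only the origin can be
irregular. By Wiener's criterion, $\O(D)$ has a basis if and only if
$$\sum_{n\geq 1}\frac{n}{\log (1/r_n)}=\infty .$$
\end{enumerate}

\subsection{Case of higher dimension.}
For any manifolds $X$ and $Y$, the space $\O(X)$ is complemented in
$\O(X\times Y)$, and $\U$ is stable under passing to complemented subspaces.
Multiplying example (a) by a polydisk, we get the
\begin{crl}
For every $n\geq 1$ there is a bounded domain of holomorphy in $\C^n$ whose space
of holomorphic functions has no basis.
\end{crl}

\noindent
These examples have infinitely generated homology. From dimension two on, no
topology is needed. Let $S$ be the strip $\{w\in\C\ |\ \ |\mathit{Im}\ w|<1\}$, and
$$H=\big\{\,(w,z)\in S\times\C\ \big\vert\ \ |z\sin\pi w|<1\big\}.$$
This is a domain of holomorphy, and it retracts by deformation onto $S\times\{0\}$.

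\begin{thm}
\label{hartogs}
$\O(H)\not\in\U$. In particular, for every $n\geq 2$, the contractible domain of
holomorphy $H\times\Delta^{n-2}$ has no basis of holomorphic functions.
(Proof is in Sect. \ref{proof_hartogs})
\end{thm}

\subsection{Remark: Coverings of punctured annuli.}
Let $A$ be an annulus of finite or infinite modulus, and $a\in A$. By
Theorem \ref{plane}, $\O(A-\{a\})$ has a basis. The universal covering of $A$
restricts to an infinite cyclic covering $D\rightarrow A-\{a\}$, where $D$ is a
strip, a half-plane or the plane, minus one orbit of a translation. In the first
two cases the orbit accumulates at a regular boundary point. Hence $\O(D)$ has
a basis if and only if $A=\C^*$.

\subsection{Remark: A related method.}
In \cite{Zaf}, non-Steinness is proved by looking at one Hartogs-Laurent
coefficient of a function. Invariance under the monodromy imposes on that
coefficient a whole family of estimates. A comparison with harmonic measure on
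longer and longer rectangles, credited there to Baernstein and Kovalev, shows that it
vanishes. On a Stein manifold, however, it could be prescribed.

Our scheme is similar. The simultaneous estimates here come from the diagonal
operators of a basis, instead of a monodromy (Lemma \ref{min}), and the comparison
with harmonic measure is Proposition \ref{P-L}. The proof of
Theorem \ref{hartogs} is closest to \cite{Zaf}: it concerns a Hartogs-Laurent
coefficient on a strip, and uses a quotient of $\sin\pi w$ to single out one point
of a \mbox{$\Z$-orbit}. No theorem of \cite{Zaf} is needed. The plan of testing a basis
against inequalities between seminorms is classical, and underlies
\cite{Dja-Mit} and \cite{Dom-Vog}.

\section{Main Proofs.}

\subsection{Proof of the ``only if'' part of the Main Theorem.}
\label{only_if}

\noindent
Our aim is: If $\O(X)\in\U$, then some core has no mixed end.

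Fix cores $K_0\subset K_1\subset\cdots$ exhausting $X$, each in the interior
of the next, and write $\|f\|_j=\sup_{K_j}|f|$.

The first lemma is the only place where the class $\U$ enters. It is valid, with
the same proof, for any complex manifold and any exhaustion by compact sets.

\begin{lem}
\label{min}
Assume $\O(X)\in\U$. There are an increasing function $\sigma$, with
$\sigma(j)\geq j$, and constants $C_j$ with the following property. For all
$d,b\in\O(X)$ there exists $f\in\O(X)$ such that, for all $j$,
\begin{align}
\|f\|_j&\leq C_j\min\big(\|d\|_{\sigma(j)},\ \|b\|_{\sigma(j)}\big),\label{both}\\
\|f-d\|_j&\leq C_j\,\|d-b\|_{\sigma(j)}.\label{close}
\end{align}
\end{lem}
\begin{proof}
View $\O(X)$ as the range of a continuous projection $P$ in a Fr\'echet space
with unconditional basis $(e_\nu)$. For a sequence $t=(t_\nu)$ with all
$|t_\nu|\leq 2$, put $D_t(\sum x_\nu e_\nu)=\sum t_\nu x_\nu e_\nu$. By
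unconditionality and the Banach-Steinhaus theorem, the operators $D_t$ are
equicontinuous. So there are $\sigma$ and $C_j$ such that
$$\|PD_t\,g\|_j\leq C_j\|g\|_{\sigma(j)}\qquad\text{for all } g\in\O(X),\ t \text{ and } j.$$
Write $d=\sum d_\nu e_\nu$ and $b=\sum b_\nu e_\nu$. Let $J$ be the set of indices
with $|d_\nu|\leq 2|b_\nu|$, and define
$$f=P\Big(\sum_{\nu\in J}d_\nu e_\nu\Big).$$
Then $f=PD_t\,d=PD_{t'}\,b$ for suitable $t$ and $t'$, which gives (\ref{both}).
For $\nu\not\in J$ we have $|d_\nu|<2|d_\nu-b_\nu|$. Since $Pd=d$, it follows
that $d-f=PD_{t''}(d-b)$ for a suitable $t''$, which gives (\ref{close}).
\end{proof}

The next proposition is of Phragm\'en-Lindel\"of type. It says that along a
non-regular end, negativity on $K$ is felt arbitrarily far away, even if $v$ is
allowed to be positive outside a fixed compact set.

\begin{prop}
\label{P-L}
Let $V$ be an end of $K=K_l$ that is not regular, and let $\gamma>0$. There
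exists $s>l$ such that for every $n\geq s$ one can find a point $x\in V-K_n$, an
index $t>n$ with $x\in K_t$, and $\delta>0$ with the following property. If $v$ is
subharmonic on $X$, and
$$v\leq-\gamma\ \text{ on } K,\qquad v\leq 0\ \text{ on } K_s,\qquad v\leq 1\ \text{ on } K_t,$$
then $v(x)\leq-\delta$.
\end{prop}
\begin{proof}
Write $p=p_K$ and $p_j=p_{K,K_j}$. Let $\beta$ be the upper limit of $p$ at
infinity in $V$. By assumption $\beta>0$. For $0<\varepsilon<1/\gamma$ define
$$a=\gamma+\frac{1-\gamma\varepsilon}{\beta+\varepsilon}.$$
When $\varepsilon\rightarrow 0$, the product $a\beta$ tends to $\gamma\beta+1$.
We fix $\varepsilon$ so small that $a\beta>1$.

Choose $i>l$ such that $p\leq\beta+\varepsilon$ on $V\cap\partial K_i$. Then choose
$s>i$ such that $p_s\geq p-\varepsilon$ on $K_i$.

Let $n\geq s$. As $a\beta>1$, there is $x\in V-K_n$ with $a\,p(x)>1$. As $p_j$
increases to $p$, there is $t>n$ such that $x$ is interior to $K_t$ and
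$$\delta:=a\,p_t(x)-1>0.$$

Now take $v$ as in the statement. The first two bounds and the maximum principle
give $v\leq-\gamma p_s$ on $K_s$. Therefore, on $V\cap\partial K_i$,
$$v\ \leq\ -\gamma p+\gamma\varepsilon
\ \leq\ 1-\gamma p-(1-\gamma\varepsilon)\frac{p}{\beta+\varepsilon}
\ =\ 1-ap\ \leq\ 1-ap_t.$$
On $V\cap\partial K_t$ we have $v\leq 1=1-ap_t$. So the harmonic function $1-ap_t$
majorizes $v$ on the part of $V$ between $\partial K_i$ and $\partial K_t$.
Evaluating at $x$ gives $v(x)\leq-\delta$.
\end{proof}

We recall the form of H\"ormander's theorem that we need (\cf \cite{Hor} 4.4 and
\cite{Dem} VIII \S 6). Fix a holomorphic $1$-form $\theta$ on $X$ without zeros,
and a smooth strictly subharmonic function $\varphi$. Put
$dA=i\theta\wedge\bar\theta$, and $|\alpha|=|\alpha/\bar\theta|$ for a
$(0,1)$-form $\alpha$. For each compact set $Q$ there is a constant $C_Q$ such
that: if $\Psi$ is continuous and subharmonic, and $\alpha$ is smooth and supported in
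$Q$, then $\dbar u=\alpha$ has a smooth solution with
\begin{equation}
\label{hormander}
\int_X|u|^2e^{-\Psi-\varphi}\,dA\ \leq\ C_Q\int_Q|\alpha|^2e^{-\Psi}\,dA .
\end{equation}
The solution of least norm depends linearly on $\alpha$.

\medskip
The third ingredient concerns non-parabolic ends. A function that is arbitrary far
out in such an end can be approximated on $K_{l-1}$ at a geometric rate. The
approximants grow at a geometric rate too, and this rate is {\em the same on all
compact sets}.

\begin{lem}
\label{approx}
Let $l\geq 1$, and let $V$ be an end of $K=K_l$ that is not parabolic. There is $c>0$
such that to each $h\in\O(X)$ one can associate functions $d$ and
$b_1,b_2,\dots$ in $\O(X)$ satisfying
\begin{align}
\|d-b_N\|_{l-1}&\leq A\,e^{-cN}\|h\|_{l+2},\label{a1}\\
\|b_N\|_j&\leq A_j\,e^{N}\|h\|_{l+2}&&\text{for all } j,\label{a2}\\
\|d\|_j&\leq A_j\,\|h\|_{j+1}&&\text{for all } j>l,\label{a3}\\
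|h(x)-d(x)|&\leq A_x\,\|h\|_{l+2}&&\text{for all } x\in V-K_{l+2}.\label{a4}
\end{align}
The constants $A$, $A_j$, $A_x$ do not depend on $h$ or $N$.
\end{lem}
\begin{proof}
Let $\psi$ be $1-p_K$ on $V$, and $0$ elsewhere. It is continuous and
subharmonic, with $0\leq\psi\leq 1$. Since $V$ is not parabolic, $\psi>0$ on $V$.

Take a smooth $\chi:X\rightarrow[0,1]$ equal to $1$ on $V-K_{l+2}$, and to $0$
outside $V-K_{l+1}$. The support $Q$ of $\dbar\chi$ is a compact subset of
$V\cap K_{l+2}$. Put $c=\min_Q\psi>0$.

For $N\geq 0$, apply (\ref{hormander}) with $\Psi=2N\psi$. We get $u_N$ with
$\dbar u_N=h\,\dbar\chi$ and
$$\int_X|u_N|^2e^{-2N\psi-\varphi}\,dA\leq C\,e^{-2cN}\|h\|_{l+2}^2 .$$
As $\psi=0$ on $K$ and $\psi\leq 1$ on $X$, this yields
\begin{equation}
\label{two_L2}
\int_K|u_N|^2e^{-\varphi}\,dA\leq C\,e^{-2cN}\|h\|_{l+2}^2,\qquad
\int_X|u_N|^2e^{-\varphi}\,dA\leq C\,e^{2N}\|h\|_{l+2}^2 .
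\end{equation}
Define the holomorphic functions
$$d=\chi h-u_0,\qquad b_N=u_N-u_0 .$$
The supremum of a holomorphic function on a compact set is controlled by its
$L^2$ norm on any neighborhood of that set. On $K$ we have $d-b_N=-u_N$, so
(\ref{a1}) follows from the first half of (\ref{two_L2}). The second half gives
(\ref{a2}) and (\ref{a3}). It also gives (\ref{a4}), because $h-d=u_0$ on the open
set $V-K_{l+2}$.
\end{proof}

Assume now $\O(X)\in\U$, and take $\sigma$ from Lemma \ref{min}. Put
$$l=\sigma(0)+1,\qquad K=K_l .$$
We claim that $K$ has no mixed end. Suppose that $V$ is one.

\medskip
{\em Choice of the parameters.} Since $V$ is not parabolic, Lemma \ref{approx}
gives $c>0$. Let $\tau>0$ be the minimum of $p_{K_0,K_{l+1}}$ on $K$, and put
$\gamma=\tau c$. Since $V$ is not regular, Proposition \ref{P-L} gives an index
$s>l$. We apply that proposition with
$$n=\sigma(s)+1\geq l+2,$$
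and obtain $x\in V-K_n$, $t$ and $\delta$. None of these depends on a function.

\medskip
{\em The estimates.} Let $h\in\O(X)$ satisfy $\|h\|_n\leq 1$. Take $d$ and $b_N$
from Lemma \ref{approx}, and let $f_N$ be the function that Lemma \ref{min}
attaches to the pair $(d,b_N)$. There is a constant $B$, independent of $h$ and
$N$, such that
\begin{align*}
\|f_N-d\|_0&\leq B\,e^{-cN}&&\text{by (\ref{close}) and (\ref{a1}), as } \sigma(0)=l-1,\\
\|f_N\|_s&\leq B&&\text{by (\ref{both}) and (\ref{a3}), as } \sigma(s)+1=n,\\
\|f_N\|_t&\leq B\,e^{N}&&\text{by (\ref{both}) and (\ref{a2}).}
\end{align*}
By (\ref{both}) again, $\|f_N\|_j\leq C_j\|d\|_{\sigma(j)}$ for all $j$. So
$(f_N)$ is a normal family. It converges to $d$ on $K_0$, hence on all of $X$, by
Vitali's theorem.

Put $g_N=(f_{N+1}-f_N)/4B$. Then
$$\|g_N\|_0\leq e^{-cN},\qquad \|g_N\|_s\leq 1,\qquad \|g_N\|_t\leq e^{N}.$$
The function $v=\frac1N\log|g_N|$ is subharmonic or identically $-\infty$. The
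first two bounds give $v\leq-c\,p_{K_0,K_{l+1}}$ on $K_{l+1}$, so $v\leq-\gamma$
on $K$. Thus Proposition \ref{P-L} applies, and
$$|g_N(x)|\leq e^{-\delta N}\qquad\text{for all } N\geq 1 .$$
Summing over $N$,
$$|d(x)|\ \leq\ |f_1(x)|+4B\sum_{N\geq 1}|g_N(x)|\ \leq\ eB+\frac{4B}{e^\delta-1}.$$
With (\ref{a4}), this bounds $|h(x)|$ by a constant that is independent of $h$.

But $K_n$ is holomorphically convex and $x\not\in K_n$. So there is $h\in\O(X)$
with $\|h\|_n\leq 1<|h(x)|$, and its powers violate the bound. The claim follows.

\subsection{Proof of the ``if'' part of the Main Theorem.}
\label{if}

\noindent
Our aim is: If a core $K$ has no mixed end, then $\O(X)$ is one of the three spaces
of Corollary \ref{three}. Each of them has a basis of monomials.

We use the one-dimensional case of the two theorems recalled in the introduction.
For a connected, non-compact Riemann surface $Y$:
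\begin{enumerate}
\item[(i)] if $Y$ has a continuous subharmonic function $\psi<0$ with
$\{\psi\leq-\varepsilon\}$ compact for all $\varepsilon>0$, then
$\O(Y)\simeq\O(\Delta)$ (\cf \cite{Zak1}, \cite{Ayt});
\item[(ii)] if every negative subharmonic function on $Y$ is constant, then
$\O(Y)\simeq\O(\C)$ (\cf \cite{AKT}).
\end{enumerate}

Let $V_1$ be the union of the regular ends of $K$, and $V_2$ the union of the
parabolic ones. Cut $V_2$ off, keeping only a thin annular collar along each
component of $\partial V_2$, and fill in each collar with a disk. This gives a
connected Riemann surface $X_1$ that contains $V_1$, with $X_1-V_1$ compact.
Exchanging the two indices gives $X_2$.

\begin{lem}
\label{pure}
If $V_1\neq\emptyset$, then $\O(X_1)\simeq\O(\Delta)$. If $V_2\neq\emptyset$, then
$\O(X_2)\simeq\O(\C)$.
\end{lem}
\begin{proof}
The function equal to $-p_K$ on $V_1$ and to $-1$ on $X_1-V_1$ satisfies (i).

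Let $v$ be negative and subharmonic on $X_2$, and let $M$ be its maximum on
$X_2-V_2$. For every large core $K'$ of $X$, the maximum principle gives
$v\leq M\,p_{K,K'}$ on $V_2\cap K'$. As $p_K=1$ on $V_2$, we get $v\leq M$ on $V_2$.
So $v$ attains its supremum, and is constant. Thus (ii) applies.
\end{proof}

If $V_2$ is empty then $X=X_1$, and if $V_1$ is empty then $X=X_2$. So we may
assume that neither is empty. Let $Y$ be the disjoint union of $X_1$ and $X_2$.
By Lemma \ref{pure}, $\O(Y)$ is isomorphic to $G=\O(\Delta)\times\O(\C)$.

\begin{lem}
\label{fredholm}
There is a continuous linear map $\O(X)\rightarrow\O(Y)$ whose kernel has finite
dimension, and whose range is closed of finite codimension.
\end{lem}
\begin{proof}
The set $V_1\cup V_2$ is open in both $X$ and $Y$, with compact complement in
each. Take a smooth function $\chi$ on it, equal to $0$ near its boundary and to
$1$ near infinity. Extend $\chi$ by $0$ to $X$ and to $Y$. Let $T_X$ and $T_Y$ be
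the linear solution operators for $\dbar$ given by (\ref{hormander}) with
$\Psi=0$, for forms supported in the compact set $\mathit{supp}\ \dbar\chi$. Define
continuous maps $\Phi:\O(X)\rightarrow\O(Y)$ and $\Phi':\O(Y)\rightarrow\O(X)$ by
$$\Phi f=\chi f-T_Y(f\,\dbar\chi),\qquad \Phi' g=\chi g-T_X(g\,\dbar\chi).$$
Then
$$\Phi'\Phi f-f=(\chi^2-1)f-\chi\,T_Y(f\,\dbar\chi)-T_X\big((\Phi f)\,\dbar\chi\big).$$
Let $L\subset X$ be the support of $1-\chi$, which is compact. On any compact set,
the $L^2$ norm of each of the three terms is at most a constant times
$\sup_L|f|$. Therefore $\Phi'\Phi-\mathit{Id}$ maps a neighborhood of $0$ into a
bounded subset of $\O(X)$, which is relatively compact by Montel's theorem.
In other words it is a compact operator. The same holds for
$\Phi\Phi'-\mathit{Id}$.

By the Riesz-Schwartz theorem \cite{Sch}, the identity plus a compact operator has
a finite-dimensional kernel and a closed range of finite codimension. Applied to
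$\Phi'\Phi$ and $\Phi\Phi'$, this gives both properties for $\Phi$.
\end{proof}

By the open mapping theorem, $\O(X)\simeq G'\times\C^r$, where $G'$ is a closed
subspace of finite codimension in $G$. Splitting off the constant term of a Taylor
series shows that $G\simeq G\times\C$. Moreover, any two closed subspaces of $G$
with the same finite codimension are isomorphic. Hence $G'\simeq G$, and
$\O(X)\simeq G$.

This completes the proofs of the Main Theorem and of Corollary \ref{three}.

\subsection{Proof of Theorem \ref{hartogs}.}
\label{proof_hartogs}
Every $f\in\O(H)$ has a Hartogs-Laurent expansion, here with no negative powers:
$$f(w,z)=\sum_{k\geq 0}g_k(w)\,z^k,\qquad g_k\in\O(S).$$
We will produce coefficients $g_k$ that are too large at a suitable integer $a$.

Exhaust $H$ by compact sets $K_j$, each in the interior of the next. We take
$K_0=\Delta_0\times\{|z|\leq\varepsilon_0\}$, where $\Delta_0\subset S$ is a closed
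disk and $\varepsilon_0>0$. Assume $\O(H)\in\U$, and take $\sigma$ from Lemma \ref{min}.

Let $\zeta:S\rightarrow\Delta$ be a conformal map. There is $r<1$ such that
$|\zeta(w)|\leq r$ on $K_{\sigma(0)}$. Choose $a\in\Z$ so large that
$\alpha=\zeta(a)$ satisfies $|\alpha|>r$, and fix $r'$ with $r<r'<|\alpha|$.
The function
$$u(w,z)=z\,\frac{\sin\pi w}{\zeta(w)-\alpha}$$
is holomorphic on $H$, and $u(a,z)=\kappa z$ with $\kappa\neq 0$.

Let $L\geq 1$ be an integer, to be chosen later. For $k\geq 1$, let $q_k$ be the sum of the
terms of degree less than $Lk$ in the Taylor series of
$\xi\mapsto(\xi-\alpha)^{-k}$ at $0$. Put
$$d_k=u^k,\qquad b_k=(z\sin\pi w)^k\,q_k\big(\zeta(w)\big).$$
Below, $C$ denotes constants independent of $k$. Let $M=1/(|\alpha|-r')$. By
Cauchy's inequalities, the Taylor coefficient of order $\nu$ is at most
$M^k/r'^{\,\nu}$ in modulus. Since $|z\sin\pi w|<1$ on $H$,
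$$\|d_k-b_k\|_{\sigma(0)}\leq C\,M^k(r/r')^{Lk},\qquad
\sup_H|b_k|\leq C\,M^k r'^{\,-Lk}.$$
Let $f_k$ be attached to $(d_k,b_k)$ by Lemma \ref{min}. Let $g_k$ be the
coefficient of $z^k$ in $f_k$, and $\tilde g_k$ the coefficient of $z^k$ in
$f_k-d_k$. Thus $g_k(a)=\kappa^k+\tilde g_k(a)$.

\medskip
{\em Lower bound for $g_k(a)$.} Take a closed rectangle $R\subset S$ with $\Delta_0$
and $a$ in its interior. There are $\varepsilon_1>0$ and $j$ such that
$R\times\{|z|\leq\varepsilon_1\}\subset K_j$. By Cauchy's inequalities in $z$,
together with (\ref{close}) and (\ref{both}),
$$\sup_{\Delta_0}|\tilde g_k|\leq C\Big(\frac{M(r/r')^L}{\varepsilon_0}\Big)^k,\qquad
\sup_{R}|\tilde g_k|\leq C\Big(\frac{\|u\|_{\sigma(j)}}{\varepsilon_1}\Big)^k .$$
Let $\omega\in(0,1)$ be the harmonic measure of $\partial\Delta_0$ in $R-\Delta_0$,
seen from $a$. The two-constants theorem gives
$$|\tilde g_k(a)|\leq C\left[\Big(\frac{M(r/r')^L}{\varepsilon_0}\Big)^{\omega}
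\Big(\frac{\|u\|_{\sigma(j)}}{\varepsilon_1}\Big)^{1-\omega}\right]^k .$$
In the bracket, only the factor $(r/r')^L$ depends on $L$. We fix $L$ so large
that the bracket is at most $|\kappa|/2$. Then
\begin{equation}
\label{large}
|g_k(a)|\geq\tfrac12|\kappa|^k\qquad\text{for all large } k.
\end{equation}

\medskip
{\em Upper bound for $g_k(a)$.} Because $a$ is an integer, $H$ contains the whole
line $\{a\}\times\C$. For any $\rho>0$, the circle $\{a\}\times\{|z|=\rho\}$ lies in
some $K_i$. By (\ref{both}) we have $\|f_k\|_i\leq C_i\sup_H|b_k|$, so
$$|g_k(a)|\leq C(\rho)\Big(\frac{M}{r'^{\,L}\rho}\Big)^k\qquad\text{for all } k .$$
For $\rho>M/(r'^{\,L}|\kappa|)$ this contradicts (\ref{large}).\hfill$\square$

\section{Open problems.}

\subsection{Higher dimension.}
We have no characterization of the Stein manifolds of dimension at least two whose
function space has a basis. The list of Corollary \ref{three} must grow, if only to
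include products such as $\Delta\times\C$. The proof of Proposition \ref{P-L} uses
the locally uniform convergence of $p_{K,K'}$ to $p_K$, which can fail for relative
extremal functions in several variables. Bounded balanced domains that are not
hyperconvex are a natural test case.

\subsection{Approximation property.}
Lemma \ref{min} selects coordinates one at a time. It therefore says nothing
about finite-dimensional decompositions, or about the bounded approximation
property. Does $\O(X)$ have the latter property for every Stein manifold $X$?

\subsection{Bundles over annuli.}
The fibers and the bases of the bundles $E_m(D,M)$ of \cite{Zaf} are Reinhardt
domains, so their function spaces have bases. Is the same true of the total
spaces? The first case to decide is the critical one, $m\log\rho(M)=2\pi^2$.

\end{document}
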